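\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\e}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\vol}{\operatorname{vol}}

\title{On the Distribution of Factorials\\ and of Polynomial Powers in Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the Extended Riemann Hypothesis, we obtain a power saving in all the sums
$\sum_{n<p}\exp(2\pi i a\,n!/p)$, $p\nmid a$, for almost all primes $p$.
For these primes the factorials are uniformly distributed modulo $p$, and every
residue is a sum of nine factorials. This answers, for almost all primes, two
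questions of Garaev, Luca and Shparlinski. We also prove, unconditionally, that the
powers $\vartheta^{f(m)}$ are uniformly distributed for every primitive root
$\vartheta$ of a finite field and every fixed nonlinear polynomial $f$.
\end{abstract}

\section{Introduction}

V.~I.~Arnold~\cite{Arn} conjectured that the coordinate vectors of the powers of a
primitive root $\vartheta$ of a finite field are uniformly distributed.
I.~E.~Shparlinski~\cite{Shp} proved this and advocated a general strategy for
algebraic dynamical systems: estimate exponential sums along an orbit, and then pass
to boxes and to smooth regions. In two situations discussed in~\cite{Shp} the first
step is missing. For nonlinear maps, the available estimates need very long orbits,
which are not known to exist. For the powers $\vartheta^{f(m)}$ with a general
polynomial $f$, they hold only on average over $\vartheta$. We supply this step for one
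basic nonlinear map, and for all polynomials $f$.

The map is $(x,y)\mapsto(x+1,(x+1)y)$ on $\F_p^2$. Off the line $y=0$, its trajectories are
\begin{equation}\label{eq:orbit}
(n,\ a\,n!),\qquad n=0,\ldots,p-1,
\end{equation}
with $a\in\F_p^*$, so their length is only the square root of the number of states.
Put $\e_r(z)=\exp(2\pi iz/r)$. For a set $\cI\subseteq\{0,\ldots,p-1\}$ of $N$
consecutive integers, let
$$
S_p(a;\cI)=\sum_{n\in\cI}\e_p(a\,n!).
$$
M.~Z.~Garaev, F.~Luca and I.~E.~Shparlinski~\cite{GLS1} single out two problems as
probably the most challenging in their study of factorials. One is to bound
$S_p(a;\cI)$ nontrivially. The other is to count the solutions of
\begin{equation}\label{eq:Waring}
n_1!+\ldots+n_\ell!\equiv\lambda\pmod p
\end{equation}
for a fixed $\ell$. They estimate double sums with $m!\,n!$ and prove that
\begin{equation}\label{eq:GLS}
\sum_{a=0}^{p-1}|S_p(a;\cI)|^{2k}\ll pN^{2k-1+1/(k+1)},
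\end{equation}
which says nothing about an individual sum. In~\cite{GLS2} they solve~\eqref{eq:Waring}
with $\ell=O((\log p)^3\log\log p)$ and conjecture that a bounded $\ell$ suffices. There
has been recent progress on the number of distinct values of $n!$ modulo $p$,
see X.~Hu~\cite{Hu}. However, we know of no nontrivial bound for $\max_{a\neq0}|S_p(a;\cI)|$,
and no bounded $\ell$, for any infinite set of primes, even conditionally.

We show that, under the {\it Extended Riemann Hypothesis\/} (ERH), almost all primes $p$ satisfy
\begin{equation}\label{eq:main}
\max_{a\in\F_p^*}\left|\sum_{n=0}^{p-1}\e_p(a\,n!)\right|\le p^{79/80},
\end{equation}
and that for these primes~\eqref{eq:Waring} with $\ell=9$ has $(1+o(1))p^8$ solutions for every
$\lambda$. With a smaller saving and a larger fixed $\ell$, the same holds on all intervals of
length at least $p^{1/2+\varepsilon}$. For the complete interval, the number of exceptional
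primes $p\le X$ can be reduced to $O(X^{1/2+\varepsilon})$. See
Theorems~\ref{thm:complete} and~\ref{thm:short}. Proofs of the ERH have very recently been announced,
see~\cite{ERH}. We have not checked them and keep it as a hypothesis. We do not
settle either problem for every prime.

Our starting point is the proof of~\eqref{eq:GLS}, which reduces the moments to counting
roots modulo $p$ of sparse sums of rising factorials, and bounds the number of roots by the
degree. To isolate the term $a=0$ one needs this number to be $1+o(1)$ on average. We prove
that, if the shifts are suitably spaced, {\it every\/} polynomial which arises is irreducible
once trivial linear factors are removed. This is Lemma~\ref{lem:irr}, which extends Schur's
classical argument for $(Z-a_1)\cdots(Z-a_d)-1$, see~\cite[Part~VIII]{PS}, to any number of terms.
We then average over $p$. The idea that irreducibility, the prime ideal theorem and positivity
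give equidistribution for almost all primes is taken from the work of E.~Breuillard and
P.~Varj\'u~\cite{BV} on the $ax+b$ Markov chain. Averaging over primes has also been used
in~\cite{BLSS,KM} to find residues missed by $n!$.

Our second result is unconditional. Let $\psi$ be a nontrivial additive character of $\F_q$,
let $\vartheta\in\F_q^*$ have order $t$, and let $f\in\Z[Z]$ be fixed, of degree at least two. We prove that
\begin{equation}\label{eq:poly}
\max_{M\le t}\left|\sum_{m=1}^M\psi(\vartheta^{f(m)})\right|\ll t^{1-\delta}
\end{equation}
for some $\delta>0$, for every primitive root $\vartheta$. In prime fields this holds whenever
$t\ge q^\varepsilon$. For individual primitive roots, such bounds have been known for
monomials, by J.~B.~Friedlander, J.~Hansen and I.~E.~Shparlinski~\cite{FHS}, and for a sparse set of
fields, by M.-C.~Chang~\cite{Chang}. In both of our proofs we shift the variable, let the resulting
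frequency run over the whole field, and study the additive relations among the shifts.

\section{The factorial dynamical system}

\subsection{Preliminaries}

By the ERH we mean the Riemann Hypothesis for the Dedekind zeta functions of all number fields.
The letter $p$ denotes a prime. In this section, implied constants may depend on
$k$, $B$, $\alpha$, $\varepsilon$, $\kappa$, the region $\Omega$ and its dimension. We put
$$
P_0(Z)=1,\qquad P_h(Z)=(Z+1)\cdots(Z+h),
$$
so that $(n+h)!=n!\,P_h(n)$. We write $\rho_Q(p)$ for the number of roots of $Q\in\Z[Z]$ in $\F_p$.

\subsection{Background on prime ideals and discrepancies}

We need the conditional prime ideal theorem, see~\cite{GM}.

\begin{lemma}\label{lem:PIT}
Assume the ERH. For a number field $\K$ of degree $d$ and discriminant $D_\K$, and $X\ge100$,
$$
\sum_{\mathrm N\mathfrak p^j\le X}\log \mathrm N\mathfrak p
=X+O\left(X^{1/2}\log X\,(\log|D_\K|+d\log X)\right),
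$$
with an absolute implied constant.
\end{lemma}

Next we recall the Koksma--Sz\"usz inequality~\cite[Theorem~1.21]{DT} and a result of
M.~Laczkovich~\cite{Lac}, in the form used in~\cite[Section~2.4]{Shp}.

\begin{lemma}\label{lem:disc}
Let $\mathbf u_1,\ldots,\mathbf u_M\in[0,1)^r$ have box discrepancy $D$. For any integer $C\ge1$,
$$
D\ll\frac1C+\frac1M\sum_{\substack{\mathbf c\in\Z^r\\0<\|\mathbf c\|_\infty\le C}}
\ \prod_{j=1}^r\frac1{1+|c_j|}\left|\sum_{m=1}^M\exp(2\pi i\,\mathbf c\cdot\mathbf u_m)\right|.
$$
A region $\Omega\subseteq[0,1]^r$ with piecewise smooth boundary contains
$M\vol\Omega+O(MD^{1/r})$ of these points.
\end{lemma}

\subsection{Sparse sums of rising factorials}

\begin{lemma}\label{lem:irr}
Let $B,r\ge1$ be integers and put $L=4B+2$. Suppose that the integers $h_j$ and $c_j$ satisfy
$h_0=0$, $h_{j+1}-h_j\ge L$ and $1\le|c_j|\le B$. Then
$$
Q=c_0P_{h_0}+c_1P_{h_1}+\ldots+c_rP_{h_r}
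$$
is irreducible over $\Q$.
\end{lemma}

\begin{proof}
We begin with an observation. If $W\in\Z[Z]$ satisfies $|W|\le B$ on a block of at least $L$
consecutive integers, then $W$ is constant on that block. Indeed, $x-x'$ divides $W(x)-W(x')$, so
$W(x)=W(x')$ when $|x-x'|>2B$. The two ends of the block are this far apart, and every
point of the block is this far from one of the ends.

Put $Q_j=c_0P_{h_0}+\ldots+c_jP_{h_j}$, and for $0\le j<r$ put
$$
I_j=\{-h_{j+1},\ldots,-h_j-1\}.
$$
Then $Q=Q_j$ on $I_j$. If $x\in I_j$ and $i<j$, the ratio $P_{h_{i+1}}(x)/P_{h_i}(x)$ is a product
of at least $L$ consecutive negative integers. Its absolute value is therefore at least
$L!>16B^2$. Hence for $j\ge1$ and $x\in I_j$,
\begin{equation}\label{eq:size}
\tfrac12|P_{h_{j-1}}(x)|\le|Q_{j-1}(x)|\le2B|P_{h_{j-1}}(x)|\le\frac{2B}{L!}|P_{h_j}(x)|.
\end{equation}

Suppose that $Q=UV$ with nonconstant $U,V\in\Z[Z]$. We prove by induction on $j=1,\ldots,r$ that,
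after possibly interchanging $U$ and $V$,
\begin{equation}\label{eq:ind}
V\equiv v_0\pmod{P_{h_j}}\qquad\text{for some integer }v_0\mid c_0.
\end{equation}
For $j=r$ this contradicts $0<\deg V<h_r$.

On $I_0$ we have $UV=c_0$. By the observation, $V$ is constant there, which gives~\eqref{eq:ind} for $j=1$.

Now assume~\eqref{eq:ind} for some $j<r$, and write $P=P_{h_j}$. Since $P$ is monic,
$$
V=v_0+Pv,\qquad U=U_0+Pu,
$$
with $u,v,U_0\in\Z[Z]$ and $\deg U_0<h_j$. Reducing $Q=UV$ modulo $P$ gives $v_0U_0=Q_{j-1}$.
On $I_j$ we have $Q=Q_{j-1}+c_jP$ and $|P|\ge L!$, so
\begin{equation}\label{eq:key}
c_j=v_0u(x)+U_0(x)v(x)+P(x)u(x)v(x),\qquad x\in I_j.
\end{equation}
If $u(x)v(x)\ne0$, we divide~\eqref{eq:key} by this integer and use~\eqref{eq:size} to get
$$
|P(x)|\le2B+|U_0(x)|\le\frac{4B}{L!}|P(x)|,
$$
which is impossible. So at every $x\in I_j$ one of the following holds:
\begin{itemize}
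\item[(a)] $v(x)=0$ and $v_0u(x)=c_j$;
\item[(b)] $u(x)=0$ and $U_0(x)v(x)=c_j$.
\end{itemize}
If $j\ge2$, then~\eqref{eq:size} gives $|U_0(x)|\ge L!/(2B)>B$. This excludes (b), so $v$ vanishes on $I_j$.
If $j=1$, then $U_0=c_0/v_0$ is an integer dividing $c_0$, so $U$ and $V$ play symmetric roles.
In both (a) and (b) we have $|u(x)|,|v(x)|\le B$. By the observation, $u$ and $v$ are constant on $I_1$,
so one of them vanishes on $I_1$, and we may assume that it is $v$.

In either case $V-v_0$ vanishes on $I_0\cup\ldots\cup I_j$, which is~\eqref{eq:ind} for $j+1$.
\end{proof}

\begin{lemma}\label{lem:roots}
Assume the ERH. Let $Q$ be as in Lemma~\ref{lem:irr}, of degree $d\le X^{1/2}$, where
$X\ge\max\{B,100\}$. Then
$$
\sum_{X<p\le2X}(\rho_Q(p)-1)\log p\le O\left(d^2X^{1/2}(\log X)^2\right).
$$
\end{lemma}

\begin{proof}
The polynomial $Q^*(Z)=c_r^{d-1}Q(Z/c_r)\in\Z[Z]$ is monic and irreducible, and
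$\rho_{Q^*}(p)=\rho_Q(p)$ for $p>B$. Since $P_h(1)=(h+1)!$, the absolute values of its coefficients
sum to at most $A=2B^d(d+1)!$. By Mahler's inequality its discriminant $\Delta$ satisfies
$|\Delta|\le d^dA^{2d-2}$, so $\log|\Delta|\ll d^2\log X$.

Let $\K$ be generated by a root of $Q^*$. Then $D_\K\mid\Delta$, and for $p\nmid\Delta$ the number
$\rho_{Q^*}(p)$ equals the number of prime ideals of $\K$ of norm $p$. The primes dividing $\Delta$
contribute at most $d\log|\Delta|\ll d^3\log X$. Thus Lemma~\ref{lem:PIT} gives
$$
\sum_{X<p\le2X}\rho_Q(p)\log p\le X+O\left(d^2X^{1/2}(\log X)^2\right).
$$
It remains to subtract $\sum_{X<p\le2X}\log p=X+O(X^{1/2}(\log X)^2)$.
\end{proof}

\subsection{Exponential sums along orbits}

Define
$$
E_k(p)=\max_{\cI}\ \frac1{N^{2k-1}}\sum_{a=1}^{p-1}|S_p(a;\cI)|^{2k},
$$
where $\cI$ runs over all intervals in $\{0,\ldots,p-1\}$ with $N\ge p^{1/2}$ elements.
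The bound~\eqref{eq:GLS} gives $E_k(p)\ll p^{1+1/(k+1)}$. For cancellation in individual sums,
the exponent has to be brought below~$1$.

\begin{theorem}\label{thm:moment}
Assume the ERH. For every integer $k\ge2$ and $X\ge2$,
$$
\sum_{p\le X}E_k(p)\ll X^{3/2+3/(k+2)}\log X.
$$
\end{theorem}

\begin{proof}
It is enough to treat $X<p\le2X$ with $X$ large. Put
$$
H=\left\lceil X^{3/(2k+4)}\right\rceil,\quad L=4k+2,\quad R=LH,\quad\cH=\{L,2L,\ldots,HL\}.
$$
Then $R\le X^{1/2}$. Consider the nonnegative quantity
$$
W_p=\sum_{0\le n<p-R}\ \sum_{z=1}^{p-1}\left|\sum_{h\in\cH}\e_p(zP_h(n))\right|^{2k}.
$$
Shifting the variable by $h\in\cH$ and averaging, we obtain
$$
S_p(a;\cI)=\frac1H\sum_{\substack{n\in\cI\\n<p-R}}\ \sum_{h\in\cH}\e_p(a\,n!\,P_h(n))+O(R).
$$
For each $n<p$, the product $z=a\,n!$ runs through $\F_p^*$ together with $a$. So the H\"older
inequality gives
\begin{equation}\label{eq:EW}
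E_k(p)\ll H^{-2k}W_p+p^{3/2-k}R^{2k}\ll H^{-2k}W_p+X^{1/2+3/(k+2)}.
\end{equation}
The last step uses $3/2-k+3k/(k+2)\le1/2+3/(k+2)$.

For $\bh=(h_1,\ldots,h_{2k})\in\cH^{2k}$ put
$$
Q_\bh=P_{h_1}+\ldots+P_{h_k}-P_{h_{k+1}}-\ldots-P_{h_{2k}}.
$$
Adding and subtracting the terms with $z=0$, we get from orthogonality
\begin{equation}\label{eq:orth}
W_p=p\sum_{\bh\in\cH^{2k}}\#\{0\le n<p-R:\ p\mid Q_\bh(n)\}-(p-R)H^{2k}.
\end{equation}
We have $Q_\bh=0$ only if $(h_1,\ldots,h_k)$ is a permutation of $(h_{k+1},\ldots,h_{2k})$, which
happens for at most $k!H^k$ vectors.

Suppose that $Q_\bh\ne0$, and collect the equal terms $P_h$. The resulting coefficients are at most
$k$ in absolute value and sum to zero, so at least two of them are nonzero. Let $h$ be the least
index with a nonzero coefficient. As $P_{h'}(Z)=P_h(Z)P_{h'-h}(Z+h)$ for $h'\ge h$, we have
$$
Q_\bh(Z)=P_h(Z)\,\widetilde Q_\bh(Z+h),
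$$
where $\widetilde Q_\bh$ has degree at most $R$ and satisfies the conditions of Lemma~\ref{lem:irr} with $B=k$.
For $0\le n<p-R$ we have $p\nmid P_h(n)$. So the count in~\eqref{eq:orth} is at most
$\rho_{\widetilde Q_\bh}(p)$, and
$$
\frac{W_p}p\le k!\,H^kp+\frac{RH^{2k}}p+\sum_{\bh:\ Q_\bh\ne0}\left(\rho_{\widetilde Q_\bh}(p)-1\right).
$$
The polynomials $\widetilde Q_\bh$ do not depend on $p$. We multiply by $\log p$, sum over $p$, and
apply Lemma~\ref{lem:roots} to each of them:
$$
\sum_{X<p\le2X}W_p\frac{\log p}p\ll H^kX^2+H^{2k+2}X^{1/2}(\log X)^2.
$$
Since every $W_p$ is nonnegative, it follows that
$$
H^{-2k}\sum_{X<p\le2X}W_p\ll X^3H^{-k}+X^{3/2}H^2\log X\ll X^{3/2+3/(k+2)}\log X.
$$
Together with~\eqref{eq:EW}, this completes the proof.
\end{proof}

Applying Theorem~\ref{thm:moment} on dyadic ranges, we see that for fixed $0<\kappa<1$,
\begin{equation}\label{eq:Markov}
E_k(p)\le p^{1/2+3/(k+2)+\kappa}
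\end{equation}
for all but $O(X^{1-\kappa}\log X)$ primes $p\le X$.

\subsection{Distribution of points in orbits and the Waring problem}

Let $J_\ell(\lambda;\cI)$ be the number of solutions of~\eqref{eq:Waring} with
$n_1,\ldots,n_\ell\in\cI$. By orthogonality,
\begin{equation}\label{eq:J}
\left|J_\ell(\lambda;\cI)-\frac{N^\ell}p\right|\le\frac1p\sum_{a=1}^{p-1}|S_p(a;\cI)|^\ell.
\end{equation}

\begin{theorem}\label{thm:complete}
Assume the ERH. All but $O(X^{439/440}\log X)$ primes $p\le X$ have the following properties.
\begin{itemize}
\item[(i)] $|S_p(a;\cI)|\le p^{79/80}$ for every $a\in\F_p^*$ and every interval $\cI$.
\item[(ii)] For every $a\in\F_p^*$ and every region $\Omega\subseteq[0,1]^2$ with piecewise smooth
boundary, the number of points $(n/p,\{a\,n!/p\})$, $0\le n<p$, in $\Omega$ is
$p\vol\Omega+O(p^{159/160}\log p)$.
\item[(iii)] For every integer $\lambda$,
$$
\left|J_9(\lambda;\{0,\ldots,p-1\})-p^8\right|\le p^{8-1/30}.
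$$
In particular, every residue modulo $p$ is a sum of nine factorials.
\end{itemize}
\end{theorem}

\begin{proof}
For $N<p^{1/2}$, part (i) is trivial. Otherwise~\eqref{eq:Markov} with $k=9$ and $\kappa=1/440$ gives
$$
|S_p(a;\cI)|^{18}\le N^{17}p^{31/40}\le p^{18\cdot79/80}.
$$

A box restricts $n$ to an interval $\cI$. We apply Lemma~\ref{lem:disc}, with $r=1$ and $C=p-1$, to the
points $\{a\,n!/p\}$, $n\in\cI$. By (i), the points in (ii) then have box discrepancy
$O(p^{-1/80}\log p)$. The last part of Lemma~\ref{lem:disc} gives (ii).

For (iii), let $\cI=\{0,\ldots,p-1\}$ and use~\eqref{eq:Markov} with $k=4,5$ and $\kappa=1/420$:
$$
\sum_{a=1}^{p-1}|S_p(a;\cI)|^8\le p^{8+\kappa},\qquad
\sum_{a=1}^{p-1}|S_p(a;\cI)|^{10}\le p^{10-1/14+\kappa}.
$$
By the Cauchy inequality the ninth moment is at most $p^{9-1/28+\kappa}=p^{9-1/30}$.
Now apply~\eqref{eq:J}.
\end{proof}

\begin{theorem}\label{thm:short}
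Assume the ERH. Let $1/2<\alpha\le1$, $0<\varepsilon<\alpha-1/2$ and $k=\lceil12/\varepsilon\rceil$.
For all but $O(X^{3/2-\alpha+\varepsilon})$ primes $p\le X$, every interval $\cI$ with $N\ge p^\alpha$
elements and every integer $\lambda$ satisfy
$$
\max_{a\in\F_p^*}|S_p(a;\cI)|\le Np^{-\varepsilon/(8k)},\qquad
J_{2k}(\lambda;\cI)=\frac{N^{2k}}p\left(1+O(p^{-\varepsilon/4})\right).
$$
\end{theorem}

\begin{proof}
Take $\kappa=\alpha-1/2-\varepsilon/2$ in~\eqref{eq:Markov}. Then $E_k(p)\le p^{\alpha-\varepsilon/4}$, so
$$
\sum_{a=1}^{p-1}|S_p(a;\cI)|^{2k}\le N^{2k}p^{-\varepsilon/4}.
$$
This gives the first claim, and by~\eqref{eq:J} also the second.
\end{proof}

\section{Polynomial powers in finite fields}

\subsection{Preliminaries}

We fix $f\in\Z[Z]$ of degree $d\ge2$ and a real $0<\eta<1$. Implied constants and $o(1)$ terms may now
depend on $f$ and $\eta$, and $\ell$ denotes a prime. Let $\psi$ be a nontrivial additive character
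of $\F_q$. We assume that $\vartheta\in\F_q^*$ has order $t$ and that
\begin{equation}\label{eq:G}
t\ge q^\eta,\qquad\max_{z\in\F_q^*}\left|\sum_{y\in\Z/t\Z}\psi(z\vartheta^y)\right|\le t^{1-\eta}.
\end{equation}
For $q\ge3$, every primitive root satisfies~\eqref{eq:G} with $\eta=1/2$. By a theorem of J.~Bourgain,
A.~A.~Glibichuk and S.~V.~Konyagin~\cite{BGK}, if $q$ is a large prime and $t\ge q^\varepsilon$,
then~\eqref{eq:G} holds with some $\eta=\eta(\varepsilon)$.

Let $\omega(t)$ be the number of distinct prime factors of $t$. We often use that the number of
divisors of $t$, and $C^{\omega(t)}$ for any fixed $C$, are $t^{o(1)}$.

\subsection{Background on exponential sums and congruences}

For $s\mid t$ put
$$
\Phi_s(y)=\max_{c\in\Z}\left|\frac1s\sum_{u=1}^s\e_s(cu)\psi(\vartheta^{y+ut/s})\right|.
$$

\begin{lemma}\label{lem:Phi}
We have $t^{-1}\sum_{y=1}^t\Phi_s(y)^4\le2/s+t^{-\eta}$. In particular, $\Phi_t(0)\le2t^{-\eta/4}$.
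\end{lemma}

\begin{proof}
Let $\zeta=\vartheta^{t/s}$. Replacing the maximum by a sum over $c$ modulo $s$, we get
$$
\Phi_s(y)^4\le\frac1{s^3}\sum_{u_1+u_2\equiv u_3+u_4\ (\mathrm{mod}\ s)}
\psi\left(\vartheta^y(\zeta^{u_1}+\zeta^{u_2}-\zeta^{u_3}-\zeta^{u_4})\right).
$$
The inner bracket equals $\zeta^{-u_1}(\zeta^{u_1}-\zeta^{u_3})(\zeta^{u_1}-\zeta^{u_4})$, so it vanishes
for at most $2s^2$ of the $s^3$ terms. For the others we average over $y$ and use~\eqref{eq:G}.
Finally, $\Phi_t(y)$ does not depend on $y$.
\end{proof}

\begin{lemma}\label{lem:Hensel}
Let $D\ge1$. At most $t^{1+o(1)}D^{-1/d}$ residues $m$ modulo $t$ satisfy $\gcd(f'(m),t)>D$.
For each $y$, at most $D^2t^{o(1)}$ of the other residues satisfy $f(m)\equiv y\pmod t$.
\end{lemma}

\begin{proof}
Let $c$ be the leading coefficient of $f'$. If $\ell^j\mid f'(m)$, then $m$ lies within $\ell$-adic
distance $(\ell^j|c|_\ell)^{-1/(d-1)}$ of one of the $d-1$ roots of $f'$. So for $g\mid t$, the proportion
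of $m$ with $g\mid f'(m)$ is $O(d^{\omega(g)}g^{-1/(d-1)})$. Summing over $g>D$ gives the first claim.

For the second, fix $g=\gcd(f'(m),t)\le D$, and let $\ell^j\,\|\,t$ and $\ell^i\,\|\,g$. If $j\le2i$, there are
at most $\ell^{2i}$ residues modulo $\ell^j$. If $j>2i$, Hensel's lemma shows that $m$ is congruent modulo
$\ell^{j-i}$ to an $\ell$-adic root of $f-y$, which leaves at most $d\ell^i$ residues. So each $g$
contributes at most $d^{\omega(t)}g^2$ solutions.
\end{proof}

For a function $F$ on $\Z/r\Z$ and $\bh\in\Z^{2k}$, define the correlation
$$
C_F(\bh)=\frac1r\sum_{y=1}^r\ \prod_{i=1}^kF(y+h_i)\overline{F(y+h_{k+i})}.
$$
The next lemma is a standard estimate for sums of products, compare~\cite{FKM}.

\begin{lemma}\label{lem:corr}
Let $\ell$ be sufficiently large in terms of $f$ and $k$. For $b\in\F_\ell$ put
$$
K_\ell(y)=\sum_{\substack{m\in\F_\ell\\f(m)=y}}\e_\ell(bm)-\mathbf 1_{b=0}.
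$$
There is a set $\cV_\ell\subseteq\F_\ell$ of at most $d^2$ elements such that
$C_{K_\ell}(\bh)=O_{d,k}(\ell^{-1/2})$ whenever $h_i-h_j\notin\cV_\ell$ for all $i<j$.
\end{lemma}

\begin{proof}
Let $\cV_\ell$ consist of the elements of $\F_\ell$ which are differences of two, possibly equal, critical
values of $f$ over $\overline\F_\ell$. The splitting fields of the polynomials $f(Z)-y-h_i$ over
$\overline\F_\ell(y)$ are tamely ramified, as $\ell>d$, and their sets of finite branch points are disjoint.
The intersection of one of them with the compositum of the others is thus tame and ramified only at
infinity, hence trivial. So these fields are linearly disjoint. It follows that for every
$J\subseteq\{1,\ldots,2k\}$ the curve
$$
f(m_i)=y+h_i,\qquad i\in J,
$$
is absolutely irreducible, of degree $d^{\#J}$ over the $y$-line.

If $b=0$, each of these curves has $\ell+O(\ell^{1/2})$ points by the Weil bound. On expanding the product
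in $C_{K_\ell}(\bh)$, the main terms cancel.

If $b\ne0$, take $J=\{1,\ldots,2k\}$. The function $m_1+\ldots+m_k-m_{k+1}-\ldots-m_{2k}$ is nonconstant on
the curve, because $m_1$ has degree $d\ge2$ over the field generated by the other coordinates. Its degree is
bounded, so Bombieri's bound~\cite[Theorem~6]{Bom} shows that the corresponding exponential sum over the
curve is $O(\ell^{1/2})$. This sum is $\ell\,C_{K_\ell}(\bh)$.
\end{proof}

\subsection{Distribution of points in orbits}

\begin{theorem}\label{thm:poly}
There is $\delta=\delta(d,\eta)>0$ such that~\eqref{eq:G} implies~\eqref{eq:poly}.
\end{theorem}

\begin{proof}
By the usual completion of sums, it is enough to save a power of $t$ in
$$
S=\frac1t\sum_{m=1}^t\e_t(bm)\psi(\vartheta^{f(m)}),
$$
uniformly in $b\in\Z$. Fix an integer $k$ with $\eta^2(2k-2)\ge1$ and put $\beta=\eta/(400k^3)$.
Let $s$ be the largest integer with $s^2\mid t$.

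\smallskip
{\it Case 1: $s\ge t^\beta$.}
We have $f(m+ut/s)\equiv f(m)+f'(m)ut/s\pmod t$. Averaging over these shifts gives
$$
|S|\le\frac1t\sum_{m=1}^t\left|\frac1s\sum_{u=1}^s\e_s(bu)\psi(\vartheta^{f(m)+f'(m)ut/s})\right|.
$$
Let $g=\gcd(f'(m),s)$. The inner average vanishes unless $g\mid b$, in which case its absolute value is
at most $\Phi_{s/g}(f(m))$. Lemma~\ref{lem:Hensel} with $D=t^{\beta/10}$, followed by the H\"older inequality
and Lemma~\ref{lem:Phi}, gives
\begin{align*}
|S|&\le t^{o(1)}D^{-1/d}+D^2t^{o(1)}\sum_{g\mid s,\ g\le D}\ \frac1t\sum_{y=1}^t\Phi_{s/g}(y)\\
&\le t^{-\beta/(10d)+o(1)}+t^{-\beta/40+o(1)}.
\end{align*}

{\it Case 2: $s<t^\beta$.}
Let $t_1$ be the product of those primes $\ell\,\|\,t$ to which Lemma~\ref{lem:corr} applies. Then
$t_0=t/t_1\ll s^3\le t^{3\beta}$. By the Chinese Remainder Theorem,
$$
\sum_{\substack{m\bmod t\\f(m)\equiv y}}\e_t(bm)=K_0(y)\prod_{\ell\mid t_1}\left(K_\ell(y)+\mathbf 1_{b_\ell=0}\right).
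$$
Here $K_0$ has period $t_0$ and $|K_0|\le t_0$, while $K_\ell$ is as in Lemma~\ref{lem:corr} with a suitable
$b_\ell\in\F_\ell$, so that $|K_\ell|\le d$. Hence $|S|\le\sum_{w\mid t_1}|T_w|$, where
$$
T_w=\frac1t\sum_{y=1}^tF_w(y)\psi(\vartheta^y),\qquad F_w=K_0\prod_{\ell\mid w}K_\ell.
$$
Note that $F_w$ has period $wt_0$ and that $|F_w|\le t_0t^{o(1)}$.

If $w\le t^{\eta/8}$, we expand $F_w$ in characters modulo $wt_0$. Lemma~\ref{lem:Phi} then gives
$$
|T_w|\le wt_0^2\,t^{-\eta/4+o(1)}\le t^{-3\beta+o(1)}.
$$

Now let $w>t^{\eta/8}$. For every $y$ we have
$T_w=t^{-1}\sum_{h=1}^tF_w(y+h)\psi(\vartheta^y\vartheta^h)$. As in the classical treatment of Gauss
sums~\cite{KS}, we let the frequency $\vartheta^y$ run over the whole field:
$$
|T_w|^{2k}\le\sum_{z\in\F_q}\left|\frac1t\sum_{h=1}^tF_w(y+h)\psi(z\vartheta^h)\right|^{2k}.
$$
Expanding the power and then averaging over $y$, we obtain
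\begin{equation}\label{eq:Tw}
|T_w|^{2k}\le\frac q{t^{2k}}\sum_{\bh\in\cR}|C_{F_w}(\bh)|,
\end{equation}
where $\cR$ is the set of $\bh\in(\Z/t\Z)^{2k}$ with
$\vartheta^{h_1}+\ldots+\vartheta^{h_k}=\vartheta^{h_{k+1}}+\ldots+\vartheta^{h_{2k}}$.
By orthogonality, \eqref{eq:G} and the choice of $k$, the number of $\bh\in\cR$ with two prescribed
coordinates is at most
\begin{equation}\label{eq:two}
t^{2k-2}/q+t^{(1-\eta)(2k-2)}\le2t^{2k-2}/q.
\end{equation}
In particular, $\#\cR\le2t^{2k}/q$.

For $i<j$, let $w_{ij}$ be the product of the primes $\ell\mid w$ with $h_i-h_j\in\cV_\ell$. For a given
$g\mid w$, at most $d^{2\omega(g)}t^2/g$ pairs $(h_i,h_j)$ have $w_{ij}=g$. By~\eqref{eq:two}, at most
$t^{2k+o(1)}q^{-1}w^{-1/(4k^2)}$ vectors $\bh\in\cR$ have some $w_{ij}>w^{1/(4k^2)}$. For these we use the
trivial bound $|C_{F_w}(\bh)|\le t_0^{2k}t^{o(1)}$.

For the remaining vectors, the product of all the $w_{ij}$ is at most $w^{1/2}$. The factors of $F_w$ have
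coprime periods, so its correlation is the product of theirs. Lemma~\ref{lem:corr} applies to each
$\ell\mid w$ dividing none of the $w_{ij}$, and gives $|C_{F_w}(\bh)|\le t_0^{2k}t^{o(1)}w^{-1/4}$.
Substituting both estimates in~\eqref{eq:Tw}, we conclude that
$$
|T_w|\le t_0\,t^{o(1)}w^{-1/(8k^3)}\le t^{3\beta-\eta/(64k^3)+o(1)}\le t^{-3\beta+o(1)}.
$$
Thus $\delta=\beta/(30d)$ is admissible in both cases.
\end{proof}

We return to the setting of Arnold. Let $\vartheta$ be a primitive root of $\F_{p^r}$, and let
$\mathbf a_m\in\{0,\ldots,p-1\}^r$ be the coordinate vector of $\vartheta^m$ in the basis
$1,\vartheta,\ldots,\vartheta^{r-1}$. Let $N_\vartheta(f;M,\Omega)$ count the $m=1,\ldots,M$ with
$p^{-1}\mathbf a_{f(m)}\in\Omega$.

\begin{theorem}
Fix $r\ge1$ and a region $\Omega\subseteq[0,1]^r$ with piecewise smooth boundary. There is
$\gamma=\gamma(d,r)>0$ such that, for every primitive root $\vartheta$ of $\F_{p^r}$ and every $M<p^r$,
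$$
N_\vartheta(f;M,\Omega)=M\vol\Omega+O_{f,r,\Omega}(p^{r-\gamma}).
$$
\end{theorem}

\begin{proof}
We may assume that $p\ge3$. A vector $\mathbf c$ with $0<\|\mathbf c\|_\infty\le(p-1)/2$ defines a nontrivial
additive character of $\F_{p^r}$. By Theorem~\ref{thm:poly} and Lemma~\ref{lem:disc}, the box discrepancy is
$O(p^{-1}+M^{-1}p^{r(1-\delta)}(\log p)^r)$. The same lemma then bounds the error term by
$O(p^{r-1/r}+p^{r-\delta}\log p)$.
\end{proof}

\section{Further remarks and extensions}

The ERH and the exceptional primes enter only through Lemma~\ref{lem:roots}. To treat every prime by our
method, one would have to show for each single $p$ that the polynomials $\widetilde Q_\bh$ have, on average
over $\bh$, at most $1+O(p^{-\delta})$ roots in $\F_p$. We do not know how to do this.

The same reduction applies to the maps $(x,y)\mapsto(x+1,G(x)y)$ with a rational function $G$, which
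generate, for example, the middle binomial coefficients and the Catalan numbers. What is missing there is an
analogue of Lemma~\ref{lem:irr}.

Finally, Theorem~\ref{thm:poly} is nontrivial only when $M$ exceeds a constant multiple of $t^{1-\delta}$.
For a general polynomial $f$, the range $M\ge q^\varepsilon$ remains open.

\end{document}
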